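\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\prf}{\noindent{\bf Proof.}\;\;}
\newcommand{\C}{\mathbb C}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bJ}{\mathbf J}
\newcommand{\bM}{\mathbf M}
\newcommand{\bK}{\mathbf K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Sing}{\operatorname{Sing}}

\title{The ring of logarithmic derivatives of the $w$-function}
\author{Claude}
\date{Autonomous unpublished manuscript}

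\begin{document}

\begin{abstract}
We determine all polynomial relations between the higher logarithmic derivatives of the $w$-function of a solution of the stationary $g$-KdV equation that depends essentially on all $g$ variables. For every $g$ and every spectral curve, singular or not, the ring generated by these derivatives has an explicit basis. It consists of partial derivatives of minors of the Hessian matrix of $\log w$. This proves the conjectures of Nakayashiki and Smirnov on affine hyperelliptic Jacobians, previously known for $g\le3$, and the conjecture of Babelon, Bernard and Smirnov on the space of KdV fields. We also obtain a converse: for a principally polarized abelian variety, such derivatives span the Abelian functions with poles on the theta divisor only if the variety is a product of hyperelliptic Jacobians.
\end{abstract}

\maketitle

\section*{Introduction}

Let $u(x,t_2,\dots,t_g)$ be a solution of the stationary $g$-KdV equation. V.M.\,Buchstaber and S.Yu.\,Shorina (\cite{BS}, Theorem 9.2) singled out a canonical solution of the equation
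\begin{equation*}
2\,\partial_x^2\log w=-u
\end{equation*}
and called it the $w$-function. If the spectral curve is nonsingular, then $w$ is a shifted Kleinian $\sigma$-function (\cite{BEL}) times an exponential factor. The same paper asks for all relations between the logarithmic derivatives of $w$ of order at least $2$, and answers with generating functions for the derivatives of orders $2$ and $3$. Generators and defining relations for hyperelliptic functions were studied further in \cite{B}, \cite{Bu1}, \cite{Bu2}.

Defining relations do not tell which expressions in the derivatives are linearly independent. For $g=1$ the answer is classical: the functions $1,\wp,\wp',\wp'',\dots$ form a basis. We solve the general

\begin{problem}\label{p1}
For an arbitrary $g$ and an arbitrary spectral curve, find a linear basis of the ring generated by the higher logarithmic derivatives of $w$.
\end{problem}

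Put $t_1=x$ and $\partial_i=\partial/\partial t_i$. If $\partial_1u,\dots,\partial_gu$ are linearly independent, the basis consists of $1$ and the functions
\begin{equation}\label{basis}
\partial_{l_1}\cdots\partial_{l_m}\det\bigl(\partial_{i_r}\partial_{j_s}\log w\bigr)_{r,s=1}^k,\qquad k\ge1,\ m\ge0,
\end{equation}
where
\begin{equation}\label{tableau}
i_1<\dots<i_k,\quad j_1<\dots<j_k,\quad i_r\le j_r,\quad j_1\le l_1\le\dots\le l_m
\end{equation}
and all indices lie between $1$ and $g$ (Theorem \ref{main}). Thus every polynomial in the logarithmic derivatives has a unique normal form, and it vanishes exactly when this form is zero.

In \cite{NS} A.\,Nakayashiki and F.A.\,Smirnov studied the affine ring of a hyperelliptic Jacobian as a module over $\C[\partial_1,\dots,\partial_g]$. They computed its character, proposed a free resolution, and conjectured that the de Rham cohomology does not change when the curve degenerates. Nakayashiki computed this cohomology for nonsingular curves (\cite{N1}). The resolution was established for $g=2$ in \cite{CN} and for $g=3$ in \cite{N2}, where a basis was also found. To our knowledge the case $g\ge4$ has remained open. The case of infinitely many variables goes back to O.\,Babelon, D.\,Bernard and F.A.\,Smirnov (\cite{BBS}). They conjectured that the KdV flows, applied to polynomials in the conserved densities, generate all differential polynomials in $u$; see also \cite{N3}.

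We prove these conjectures in Sections \ref{secNS} and \ref{secBBS}. The new step is the reduction of Section \ref{secred}, which rests on one identity for generating functions. The complex and the character count of Section \ref{secmod} are due to \cite{NS}.

The functions \eqref{basis} make sense for any theta function. This leads to

\begin{problem}\label{p2}
Find all principally polarized abelian varieties for which these functions span the ring of Abelian functions with poles on the theta divisor.
\end{problem}

In Section \ref{secconv} we show that they are exactly the products of hyperelliptic Jacobians. The necessity of this condition is deduced from the theory of Hodge ideals (\cite{MP}) and the recent preprint \cite{HJ}. No other result of this paper depends on these two works.

\section{Preliminaries}

We use the Jacobi--Mumford form of the stationary KdV hierarchy; see \cite{Mum}, Chapter IIIa. Let $\bA$ be the ring of polynomials in the $3g+1$ coefficients of
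\begin{equation*}
a(z)=\sum_{i=1}^ga_iz^{g-i},\quad b(z)=z^g+\sum_{i=1}^gb_iz^{g-i},\quad c(z)=z^{g+1}+\sum_{i=1}^{g+1}c_iz^{g+1-i}.
\end{equation*}
The equality
\begin{equation}\label{f}
a(z)^2+b(z)c(z)=f(z)=z^{2g+1}+f_1z^{2g}+\dots+f_{2g+1}
\end{equation}
makes $\bA$ an algebra over the polynomial ring $\Lambda=\C[f_1,\dots,f_{2g+1}]$. For $\lambda\in\C^{2g+1}$ denote by $\bA_\lambda$ the quotient of $\bA$ by the relations $f_i=\lambda_i$.

Define derivations $\partial_1,\dots,\partial_g$ of $\bA$ through $D(s)=\sum_is^{g-i}\partial_i$:
\begin{equation}\label{flows}
\begin{aligned}
D(s)b(z)&=2\,\frac{a(s)b(z)-a(z)b(s)}{z-s},\\
D(s)a(z)&=\frac{c(z)b(s)-b(z)c(s)}{z-s}-b(z)b(s),\\
D(s)c(z)&=2\,\frac{a(z)c(s)-c(z)a(s)}{z-s}+2a(z)b(s).
\end{aligned}
\end{equation}
They commute and annihilate $f(z)$ (\cite{Mum}, Chapter IIIa, \S3). Put $\cD=\C[\partial_1,\dots,\partial_g]$ and $\partial\bA=\sum_i\partial_i\bA$. A prime denotes $\partial_1$, and a dot denotes the derivative in the spectral variable $z$. From \eqref{flows} we get
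\begin{equation}\label{xflow}
a=\tfrac12b',\quad c=(z+u)b-\tfrac12b'',\quad \partial_ib_1=b_i',\qquad\text{where }u=f_1-2b_1.
\end{equation}
All these formulas are homogeneous for the weights
\begin{equation*}
\deg a_i=2i+1,\quad \deg b_i=\deg c_i=\deg f_i=2i,\quad \deg\partial_i=2i-1,\quad\deg z=\deg s=2.
\end{equation*}
The Hilbert series of a graded space $E$ is denoted by $\ch E$.

Let $F(z,s)=\sum_{i=0}^g(zs)^{g-i}\bigl(f_{2i}(z+s)+2f_{2i+1}\bigr)$, where $f_0=1$. Then $F(z,z)=2f(z)$. Put
\begin{equation}\label{h}
h(z,s)=\frac{2a(z)a(s)+b(z)c(s)+c(z)b(s)-F(z,s)}{(z-s)^2}=\sum_{i,j=1}^gh_{ij}z^{g-i}s^{g-j}.
\end{equation}
The numerator is symmetric and vanishes at $z=s$, so $h(z,s)$ is a polynomial. We have $h_{ij}=h_{ji}$, $\deg h_{ij}=2i+2j-2$ and $h_{1i}=b_i$.

Let $u$ be a solution of the stationary $g$-KdV equation, holomorphic near $t=0$. Let $u_1=u,u_2,\dots,u_g$ and $\mu_1,\dots,\mu_{2g}$ be the functions and constants attached to it in \cite{BS}. Put $b_i=-u_i/2$ and define $a$, $c$ by \eqref{xflow}. With $\xi=1/z$, Theorems 3.2 and 4.1 of \cite{BS} say that $(a,b,c)$ solves \eqref{flows}, and that $f_1=0$, $f_{i+1}=\mu_i/4$. The functions $p_{ij}$ of \cite{BS} equal $-2h_{ij}$. So the $w$-function is determined by
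\begin{equation}\label{w}
\partial_i\partial_j\log w=h_{ij},\qquad w(0)=1,\quad\partial_iw(0)=0.
\end{equation}
The compatibility of \eqref{w} is proved again in Lemma \ref{lemzeta}. It means that $\partial_kh_{ij}$ is symmetric in $i,j,k$.

Let $\bJ$ be the polynomial ring in variables $\varphi_K$, where $K$ runs over the unordered sequences of at least two indices from $\{1,\dots,g\}$. Put $\partial_i\varphi_K=\varphi_{Ki}$ and $\deg\varphi_K=\sum_{i\in K}(2i-1)$. One should think of $\varphi_K$ as the derivatives of an arbitrary function. The substitution $\varphi_{ij}\mapsto h_{ij}$ extends to a graded homomorphism $\bJ\to\bA$ commuting with $\cD$.

\begin{defn}
For $I=(i_1<\dots<i_k)$ and $J=(j_1<\dots<j_k)$ put $\Delta_{I,J}=\det(\varphi_{i_rj_s})$; for $k=0$ this is $1$. The \emph{module of minors} is the $\cD$-submodule $\bM\subset\bJ$ generated by all $\Delta_{I,J}$.
\end{defn}

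\section{A reduction modulo derivatives}\label{secred}

Let $\bB\subset\bA$ be the $\Lambda$-subalgebra generated by $b_1,\dots,b_g$. In this section we show that $\bB$ generates $\bA$ as a $\cD$-module.

Consider the following power series in $z^{-1}$:
\begin{equation*}
\psi(z)=\frac{a(z)}{b(z)},\qquad \ell(z)=\log\frac{b(z)}{z^g},\qquad \kappa(z)=\frac{f(z)}{b(z)^2}-z.
\end{equation*}
The series $\psi$ and $\ell$ have no constant terms. The coefficients of $\ell$ generate $\bB$ over $\Lambda$, and the coefficients of $\kappa$ lie in $\bB$. Since $a=b\psi$ and $c=(f-a^2)/b$, the coefficients of $\psi$ generate $\bA$ over $\bB$.

Write $\psi[z,s]=(\psi(z)-\psi(s))/(z-s)$, and similarly for other series. This is a power series in $z^{-1}$ and $s^{-1}$. Put $\nabla(s)=b(s)^{-1}D(s)$. This is a power series in $s^{-1}$ whose coefficients are derivations of $\bA$.

\begin{lem}\label{lemnabla}
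We have
\begin{align}
\nabla(s)\ell(z)&=-2\psi[z,s],\label{nl}\\
\nabla(s)\psi(z)&=\frac{(\psi(z)-\psi(s))^2}{z-s}+\kappa[z,s].\label{npsi}
\end{align}
For every $G\in\bA$, all coefficients of $\bigl(\nabla(s)+2\dot\psi(s)\bigr)G$ lie in $\partial\bA$.
\end{lem}

\prf Formula \eqref{nl} is the first equation of \eqref{flows} divided by $b(z)b(s)$. Since $c/b=z+\kappa-\psi^2$, the second equation gives
\begin{equation*}
\frac{\nabla(s)a(z)}{b(z)}=(c/b)[z,s]-1=\kappa[z,s]-\bigl(\psi(z)+\psi(s)\bigr)\psi[z,s].
\end{equation*}
Subtracting $\psi(z)\nabla(s)\ell(z)$, we obtain \eqref{npsi}. Finally, by \eqref{nl},
\begin{equation*}
\sum_{i=1}^gs^{g-i}\partial_i\Bigl(\frac{G}{b(s)}\Bigr)=\nabla(s)G-G\,\bigl(\nabla(s)\ell(z)\bigr)\big|_{z=s}=\nabla(s)G+2\dot\psi(s)G.\qed
\end{equation*}

Let $z_1,\dots,z_k$ be independent variables and $\Psi=\psi(z_1)\cdots\psi(z_k)$. Denote by $\Psi_j$ this product without the $j$-th factor, and by $\Psi_{ij}$ the product without the $i$-th and $j$-th factors. The following identity is the key to the paper.

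\begin{lem}\label{lemkey}
For every $G\in\bA$,
\begin{multline}\label{key}
\sum_{j=1}^k\bigl(\nabla(z_j)+2\dot\psi(z_j)\bigr)(G\Psi_j)\\
=2\sum_{j=1}^k\frac{\partial}{\partial z_j}(G\Psi)+\sum_{j=1}^k\Psi_j\,\nabla(z_j)G+2G\sum_{i<j}\kappa[z_i,z_j]\,\Psi_{ij}.
\end{multline}
\end{lem}

\prf The terms with $\dot\psi(z_j)$ give the first sum on the right, and the action of $\nabla(z_j)$ on $G$ gives the second. The remaining terms are
\begin{equation*}
G\sum_{i<j}\bigl(\nabla(z_j)\psi(z_i)+\nabla(z_i)\psi(z_j)\bigr)\Psi_{ij}.
\end{equation*}
The first summand of \eqref{npsi} is antisymmetric in $z,s$, and the second is symmetric. So the bracket equals $2\kappa[z_i,z_j]$. \qed

\begin{lem}\label{lemtrans}
Let $X=\sum X_nz_1^{-n_1}\cdots z_k^{-n_k}$, where all $n_j\ge1$ and the $X_n$ belong to a complex vector space. If $\sum_j\partial X/\partial z_j=0$, then $X=0$.
\end{lem}

\prf Suppose $X\ne0$. Among the $n$ with $X_n\ne0$ and the least sum $n_1+\dots+n_k$, choose one with the largest $n_1$. Then the coefficient of $z_1^{-n_1-1}z_2^{-n_2}\cdots z_k^{-n_k}$ in $\sum_j\partial X/\partial z_j$ is $-n_1X_n\ne0$. \qed

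\begin{thm}\label{thmred}
We have $\bA=\bB+\partial\bA$. Consequently, $\bB$ generates the $\cD$-module $\bA$.
\end{thm}

\prf Put $E=\bB+\partial\bA$. This is a $\Lambda$-submodule of $\bA$. Let $P_{k,m}$ be the $\Lambda$-span of all products of $k$ coefficients of $\psi$ and $m$ coefficients of $\ell$. These spaces span $\bA$. We prove that $P_{k,m}\subset E$ by induction on $(k,m)$ in the lexicographic order. For $k=0$ we have $P_{0,m}\subset\bB$.

Let $k\ge1$. Apply \eqref{key} to a product $G$ of $m$ coefficients of $\ell$. By Lemma \ref{lemnabla}, the coefficients of the left-hand side lie in $\partial\bA$. On the right-hand side, the second sum vanishes if $m=0$; otherwise its coefficients lie in $P_{k,m-1}$ by \eqref{nl}. The third sum vanishes if $k=1$; otherwise its coefficients lie in $\sum_{n}P_{k-2,n}$.

By the induction hypothesis, all coefficients of $\sum_j\partial(G\Psi)/\partial z_j$ therefore lie in $E$. Lemma \ref{lemtrans}, applied to the space $\bA/E$, shows that all coefficients of $G\Psi$ lie in $E$. As $G$ varies, they span $P_{k,m}$ over $\Lambda$. This proves the first statement.

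The second statement follows by induction on the weight, because every $\partial_i$ has positive weight. \qed

\section{Closed forms associated with the $w$-function}

In this section we replace the generators $\bB$ by the minors of the matrix $(h_{ij})$. The argument is an algebraic form of the classical expression of the functions $\partial_i\log\sigma$ through integrals of the second kind (\cite{BEL}). For infinitely many variables the analogous step is in \cite{N3}, \S6.

Let $\Omega^k$ be the space of $k$-forms in $dt_1,\dots,dt_g$ with coefficients in $\bA$, with the differential $d=\sum_i dt_i\wedge\partial_i$. Put $\vol=dt_1\wedge\dots\wedge dt_g$, so that $d\Omega^{g-1}=(\partial\bA)\,\vol$.

Identify a $1$-form $\sum\alpha_idt_i$ with the polynomial $\alpha(s)=\sum\alpha_is^{g-i}$. Then $dG$ corresponds to $D(s)G$, and $\alpha$ is closed if and only if $D(v)\alpha(s)$ is symmetric in $s,v$. For $Q\in\bA[s]$ let $\rho(Q)$ be the $1$-form given by the remainder of $Q(s)$ modulo $b(s)$. In particular, $\rho(s^{g-i})=dt_i$.

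\begin{lem}\label{lemclosed}
The forms $\rho(s^m)$, $m\ge0$, are closed (cf.\ \cite{BS}, Lemma 7.1).
\end{lem}

\prf The series $\sum_mz^{-m-1}\rho(s^m)$ corresponds to
\begin{equation*}
\frac{b(z)-b(s)}{(z-s)\,b(z)},
\end{equation*}
since this expression has degree less than $g$ in $s$ and is congruent to $1/(z-s)$ modulo $b(s)$. By \eqref{nl}, the operator $D(v)$ takes it to
\begin{equation*}
-\frac{2b(s)b(v)}{b(z)}\cdot\frac{\psi[z,v]-\psi[s,v]}{z-s}.
\end{equation*}
The last factor is the second divided difference of $\psi$, so it is symmetric in $z,s,v$. \qed

Put $\eta_k=\sum_jh_{kj}dt_j$ for $k\le g$, and $\eta_k=0$ for $k>g$. Define $\phi_k\in\bA$ and $r_k\in\Lambda[s]$ by the expansions at $z=\infty$
\begin{equation*}
\phi(z)=\dot a(z)-a(z)\frac{\dot b(z)}{b(z)}=\sum_{k\ge1}\phi_kz^{g-k},\qquad\frac{F(z,s)}{(z-s)^2}=\sum_{k\ge1}r_k(s)z^{g-k}.
\end{equation*}

\begin{lem}\label{lemzeta}
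For all $k\ge1$ we have $\rho(r_k)=d\phi_k-\eta_k$. In particular, the forms $\eta_k$ are closed. The polynomials $1,s,\dots,s^{g-1},r_1,r_2,\dots$ form a basis of $\Lambda[s]$ over $\Lambda$.
\end{lem}

\prf We compute in $\bA[s]((z^{-1}))$, coefficientwise modulo $b(s)$. By \eqref{flows},
\begin{equation*}
D(s)a(z)\equiv-\frac{b(z)c(s)}{z-s},\qquad D(s)\ell(z)\equiv\frac{2a(s)}{z-s}.
\end{equation*}
Hence
\begin{align*}
D(s)\phi(z)&=\Bigl(\frac{\partial}{\partial z}-\frac{\dot b(z)}{b(z)}\Bigr)D(s)a(z)-a(z)\frac{\partial}{\partial z}D(s)\ell(z)\\
&\equiv\frac{b(z)c(s)+2a(z)a(s)}{(z-s)^2}\equiv h(z,s)+\frac{F(z,s)}{(z-s)^2}.
\end{align*}
The coefficient of $z^{g-k}$ gives $d\phi_k=\eta_k+\rho(r_k)$. The form $\eta_k$ is then closed by Lemma \ref{lemclosed}.

The polynomial $r_k$ is homogeneous of weight $2(g+k-1)$. If all $f_i$ with $i\ge1$ vanish, then $F=(zs)^g(z+s)$ and $r_k=(2k-1)s^{g+k-1}$. So in general $r_k$ has degree $g+k-1$ in $s$ and leading coefficient $2k-1$. This proves the last statement. \qed

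\begin{thm}\label{thmonto}
The map $\Lambda\otimes\bM\to\bA$ is surjective.
\end{thm}

\prf Let $z_1,\dots,z_g$ be the roots of $b(z)$. The remainder of $s^m$ modulo $b(s)$ takes the value $z_j^m$ at $s=z_j$. Therefore
\begin{equation*}
\rho(s^{m_1})\wedge\dots\wedge\rho(s^{m_g})=\frac{\det(z_j^{m_i})}{\det(z_j^{g-i})}\,\vol.
\end{equation*}
These quotients include all Schur polynomials in $z_1,\dots,z_g$, so they span $\bB$ over $\Lambda$.

By Lemma \ref{lemzeta}, each $\rho(s^m)$ is the sum of an exact form and a $\Lambda$-linear combination of the closed forms $dt_i$, $\eta_i$. A product of closed forms with an exact factor is exact. A product of $g$ forms taken from the $dt_i$ and $\eta_i$ is either zero or, up to sign, a minor of $(h_{ij})$ times $\vol$. Hence every element of $\bB$ is congruent modulo $\partial\bA$ to a $\Lambda$-linear combination of minors. By Theorem \ref{thmred} the same holds for every element of $\bA$. Induction on the weight completes the proof. \qed

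\section{The module of minors}\label{secmod}

Here we show that the map of Theorem \ref{thmonto} is also injective.

Let $V$ be the vector space with basis $\epsilon_1,\dots,\epsilon_g,\nu_1,\dots,\nu_g$, graded by $\deg\nu_i=-\deg\epsilon_i=2i-1$. Put
\begin{equation*}
\omega=\sum_{i=1}^g\epsilon_i\wedge\nu_i,\qquad W^k={\textstyle\bigwedge^k}V\big/\omega\wedge{\textstyle\bigwedge^{k-2}}V,\qquad 0\le k\le g.
\end{equation*}
Recall that multiplication by $\omega$ is injective on $\bigwedge^kV$ for $k<g$, and that $W^k$ is a nonzero irreducible representation of the symplectic group.

The formula $\delta(P\otimes y)=\sum_i\partial_iP\otimes(\epsilon_i\wedge y)$ defines a complex
\begin{equation}\label{complex}
0\to\cD\otimes W^0\xrightarrow{\ \delta\ }\cD\otimes W^1\xrightarrow{\ \delta\ }\cdots\xrightarrow{\ \delta\ }\cD\otimes W^g.
\end{equation}
Give $P\otimes y$ the weight $\deg P+\deg y+g^2$. Let $N$ be the cokernel of the last map. The next lemma is contained in \cite{NS}; we include its short proof.

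\begin{lem}\label{lemNS}
The complex \eqref{complex} is a free resolution of $N$, and $\ch\Lambda\cdot\ch N=\ch\bA$.
\end{lem}

\prf The complex $\cD\otimes\bigwedge^\bullet V$ is the tensor product of the Koszul complex of $\partial_1,\dots,\partial_g$ and the exterior algebra on the $\nu_i$. So it is exact in degrees less than $g$. Suppose that $y$ has degree $k<g$ and $\delta y=\omega\wedge y_1$. Then $\omega\wedge\delta y_1=0$, so $\delta y_1=0$ and $y_1=\delta y_2$. Now $y-\omega\wedge y_2$ is a cocycle, hence a coboundary. This proves exactness.

Put $e_k=\ch\bigwedge^kV=q^{-k(2g-k)}\binom{2g}{k}_{q^2}$, where the last factor is the Gaussian binomial coefficient. Then $\ch W^k=e_k-e_{k-2}$, and the alternating sum telescopes:
\begin{equation*}
\frac{\ch N}{\ch\cD}=q^{g^2}(e_g-e_{g-1})=\binom{2g}{g}_{q^2}-q\binom{2g}{g-1}_{q^2}=\binom{2g}{g}_{q^2}\frac{(1-q)(1+q^{2g+1})}{1-q^{2g+2}}.
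\end{equation*}
On the other hand, the weights of the generators give
\begin{equation}\label{chA}
\frac{\ch\bA}{\ch\Lambda}=\frac{\prod_{i=g+2}^{2g+1}(1-q^{2i})}{\prod_{n=2}^{2g+1}(1-q^n)}.
\end{equation}
Dividing \eqref{chA} by $\ch\cD=\prod_{i=1}^g(1-q^{2i-1})^{-1}$, we get
\begin{equation*}
\frac{1-q}{1-q^{2g+1}}\binom{2g}{g}_{q^2}\frac{1-q^{4g+2}}{1-q^{2g+2}},
\end{equation*}
which is the same expression. \qed

Consider forms with coefficients in $\bJ$. The substitution $\epsilon_i\mapsto dt_i$, $\nu_i\mapsto\sum_j\varphi_{ij}dt_j$ takes every $y\in\bigwedge V$ to a closed form $\bar y$. We have $\bar\omega=0$ because $\varphi_{ij}=\varphi_{ji}$. Define
\begin{equation*}
\ev:\cD\otimes W^g\to\bM,\qquad\ev(P\otimes y)=P(\bar y/\vol).
\end{equation*}
This map is surjective and preserves weights. Since the forms $\bar y$ are closed, $\ev\circ\delta=0$.

\begin{thm}\label{thmiso}
The map $\ev$ induces an isomorphism $N\to\bM$. The map $\Lambda\otimes\bM\to\bA$ is an isomorphism of graded $\Lambda\otimes\cD$-modules. In particular, $\bM\to\bA_\lambda$ is an isomorphism of $\cD$-modules for every $\lambda\in\C^{2g+1}$.
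\end{thm}

\prf By Theorem \ref{thmonto} both maps in $\Lambda\otimes N\to\Lambda\otimes\bM\to\bA$ are surjective. They preserve weights. By Lemma \ref{lemNS} the first and the last space have the same finite dimension in each weight. So both maps are bijective. \qed

\section{A basis of the ring of logarithmic derivatives}

\begin{defn}
A \emph{tableau} is a triple $T=(I,J,L)$ of sequences $I=(i_1,\dots,i_k)$, $J=(j_1,\dots,j_k)$, $L=(l_1,\dots,l_m)$ of indices from $\{1,\dots,g\}$, with $k\ge1$ and $m\ge0$, that satisfies \eqref{tableau}. Put $\Delta_T=\partial_{l_1}\cdots\partial_{l_m}\Delta_{I,J}$.
\end{defn}

In other words, $T$ is a semistandard Young tableau of shape $(m+2,2^{k-1})$. Its first two columns are $I$ and $J$, and $L$ is the rest of its first row. For $m=0$ the $\Delta_T$ are the standard minors of a symmetric matrix (\cite{DP}).

\begin{lem}\label{lemtab}
The elements $1$ and $\Delta_T$ form a basis of $\bM$.
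\end{lem}

\prf We first prove independence. The element $\Delta_T$ has degree $k$ in the variables $\varphi_K$, so we may fix $k$. Take variables $p_{r,i}$ with $1\le r\le k$, $1\le i\le g$, and consider the linear map
\begin{equation*}
\varphi_{K_1}\cdots\varphi_{K_k}\mapsto\sum_{\sigma\in S_k}\prod_{r=1}^k\prod_{i\in K_r}p_{\sigma(r),i}.
\end{equation*}
It takes $\Delta_T$ to $\det(p_{r,i_s})\det(p_{r,j_s})\prod_{n=1}^m(p_{1,l_n}+\dots+p_{k,l_n})$. Use the lexicographic order with $p_{1,1}>\dots>p_{1,g}>p_{2,1}>\dots>p_{k,g}$. The leading monomial of this product is
\begin{equation*}
p_{1,l_1}\cdots p_{1,l_m}\prod_{r=1}^kp_{r,i_r}p_{r,j_r}.
\end{equation*}
It records the rows of $T$, so distinct tableaux have distinct leading monomials. Independence follows.

By the dual Jacobi--Trudi formula there are $\binom gk^2-\binom g{k-1}\binom g{k+1}$ tableaux with $m=0$ and a given $k$. Together with $1$ they give $\binom{2g}g-\binom{2g}{g-2}=\dim W^g$ independent elements of $\ev(1\otimes W^g)$. So every minor is a linear combination of standard minors of the same weight.

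We now show, by induction on the weight of $\Delta_{I,J}$, that every derivative $\partial_{l_1}\cdots\partial_{l_m}\Delta_{I,J}$ lies in the span of $1$ and the $\Delta_T$. The empty minor is trivial, and we may assume that $\Delta_{I,J}$ is standard. If all $l_n\ge j_1$, there is nothing to prove. Otherwise some $l_n=j_0<j_1$. The form $\overline{\nu_{i_1}\wedge\dots\wedge\nu_{i_k}}$ is closed, which gives the Piola identity
\begin{equation}\label{piola}
\sum_{r=0}^k(-1)^r\partial_{j_r}\Delta_{I,(j_0,\dots,\widehat{j_r},\dots,j_k)}=0.
\end{equation}
It expresses $\partial_{j_0}\Delta_{I,J}$ through derivatives of minors of smaller weight. \qed

To pass from $\bA_\lambda$ to a single solution we need the following fact.

\begin{lem}\label{lemdomain}
For every $\lambda$ the ring $\bA_\lambda$ is an integral domain of dimension $g$.
\end{lem}

\prf Eliminate $c$. Then $Y=\operatorname{Spec}\bA_\lambda$ is given in the $2g$-dimensional space of pairs $(a,b)$ by the $g$ equations $a^2\equiv f\pmod b$. So all its components have dimension at least $g$.

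Let $Y^\circ\subset Y$ be the open set where $b$ has simple roots and is prime to $f$. The differential of the equations with respect to $a$ is multiplication by $2a$ in $\C[z]/(b)$, which is invertible on $Y^\circ$. So $Y^\circ$ is smooth of dimension $g$. The curve $y^2=f(z)$ is irreducible because $\deg f$ is odd. By interpolation, $Y^\circ$ is the image of an open subset of its $g$-th power. So $Y^\circ$ is irreducible.

A point of $Y$ is determined by the roots $z_j$ of $b$, their multiplicities $m_j$, and the residue classes of $a$ modulo $(z-z_j)^{m_j}$. If $f(z_j)\ne0$, there are two such classes, so this root contributes one parameter. If $f(z_j)=0$, then $z_j$ lies in a finite set and $a(z_j)=0$, so this root contributes at most $m_j-1$ parameters. Hence $\dim(Y\setminus Y^\circ)<g$, and $Y^\circ$ is dense in $Y$. Thus $Y$ is an irreducible, generically reduced complete intersection, and therefore it is reduced. \qed

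We can now solve Problem \ref{p1}.

\begin{thm}\label{main}
Let $g\ge1$.
\begin{enumerate}
\item The images of $1$ and the $\Delta_T$ form a basis of $\bA$ over $\Lambda$, and a basis of $\bA_\lambda$ over $\C$ for every $\lambda$.
\item Let $w$ be the $w$-function of a solution $u$ of the stationary $g$-KdV equation. Let $R_w$ be the $\C$-algebra generated by the derivatives of $\log w$ of order at least $2$. Then $1$ and the functions \eqref{basis}, subject to \eqref{tableau}, span $R_w$.
\item These functions form a basis of $R_w$ if and only if $\partial_1u,\dots,\partial_gu$ are linearly independent.
\end{enumerate}
\end{thm}

\prf Statement (1) follows from Theorem \ref{thmiso} and Lemma \ref{lemtab}.

The solution $u$ defines a holomorphic map $\gamma:t\mapsto(a,b,c)$ from a neighbourhood of $0\in\C^g$ to some fibre $Y=\operatorname{Spec}\bA_\lambda$. By \eqref{w}, the homomorphism $\gamma^*$ takes the image of $\Delta_T$ to the function \eqref{basis}. Its image contains all derivatives of $\log w$ of order at least $2$. By (1), this image is $R_w$ and is spanned by the stated functions. This proves (2).

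The functions $-\frac12\partial_iu=\partial_i\partial_1^2\log w$ are among the functions \eqref{basis}, so the condition in (3) is necessary. Conversely, assume that it holds. Suppose that a combination $\sum\alpha_i\partial_i$ with constant coefficients vanishes at the point $\gamma(0)$. Since it commutes with all the flows, it vanishes on the whole image of $\gamma$. Then $\sum\alpha_i\partial_iu=0$, so all $\alpha_i$ are zero. Thus $\gamma$ is an immersion at $0$, and its image lies in no subvariety of dimension less than $g$. By Lemma \ref{lemdomain}, $\gamma^*$ is injective, and (3) follows from (1). \qed

The linear independence in (3) is the standing assumption of \cite{BS}, Section 2. No condition is imposed on the spectral curve.

\begin{cor}\label{correl}
Suppose that $\partial_1u,\dots,\partial_gu$ are linearly independent. Let $\mathbf I_w\subset\bJ$ be the ideal of all polynomial relations between the higher logarithmic derivatives of $w$. Then
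\begin{equation*}
\bJ=\bM\oplus\mathbf I_w.
\end{equation*}
For $P\in\bJ$, the coordinates of its component in $\bM$ are polynomials in $\mu_1,\dots,\mu_{2g}$ that depend only on $P$.
\end{cor}

\prf The map $\bJ\to R_w$ restricts to an isomorphism on $\bM$. The coordinates are obtained by expanding the image of $P$ in the $\Lambda$-basis of $\bA$. \qed

In particular, a linear relation between the derivatives of minors of the Hessian of $\log w$ holds only if it holds for the Hessian of every function.

\section{Applications}

\subsection{The conjectures of Nakayashiki and Smirnov}\label{secNS}

Let $\Omega^\bullet_\lambda$ be the complex of forms with coefficients in $\bA_\lambda$. The weights induce an increasing filtration on $\bA_\lambda$, called the KP filtration in \cite{N2}.

\begin{thm}\label{thmNS}
For every $g$ and every $\lambda\in\C^{2g+1}$ the following statements hold.
\begin{enumerate}
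\item The complex \eqref{complex}, augmented by $\ev$, is a free resolution of each of the $\cD$-modules $\bA_\lambda$ and $\gr\bA_\lambda$.
\item The $\Lambda$-modules $H^k(\Omega^\bullet)$ are free, and their specializations at $\lambda$ are the spaces $H^k(\Omega_\lambda^\bullet)$.
\item The substitution $\epsilon_i\mapsto dt_i$, $\nu_i\mapsto\eta_i$ gives isomorphisms $W^k\to H^k(\Omega^\bullet_\lambda)$ for $0\le k\le g$.
\end{enumerate}
\end{thm}

Statement (1) contains Conjecture 1 of \cite{N2}. Statements (2) and (3) contain Conjectures 1 and 2 of \cite{NS}. For nonsingular curves the cohomology was found in \cite{N1}.

\medskip
\prf Under the isomorphism $\bM\to\bA_\lambda$ of Theorem \ref{thmiso}, the $n$-th term of the filtration corresponds to the sum of the components of $\bM$ of weight at most $n$. So $\gr\bA_\lambda\cong\bM$, and (1) follows from Lemma \ref{lemNS}.

By the same theorem, $\Omega^\bullet$ is the tensor product of $\Lambda$ and the Koszul complex of $\bM$, while $\Omega^\bullet_\lambda$ is this Koszul complex itself. This gives (2).

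The differential $\delta$ vanishes modulo $\partial_1,\dots,\partial_g$. Therefore
\begin{equation*}
H^k(\Omega^\bullet_\lambda)\cong\operatorname{Tor}^{\cD}_{g-k}(\bM,\C)\cong W^k.
\end{equation*}
It remains to check that the map in (3) is injective. For $k=g$ it is the isomorphism $W^g\to\bM/\sum_i\partial_i\bM$. The maps in (3) respect exterior products. So an element $y$ of the kernel in degree $k$ satisfies $y\wedge\bigwedge^{g-k}V=0$ in $W^g$. The elements with this property form a subrepresentation of $W^k$, which is proper because $W^g\ne0$. Since $W^k$ is irreducible, $y=0$. \qed

\subsection{The space of KdV fields}\label{secBBS}

Let $\bK=\C[u,u',u'',\dots]$, with $\deg u^{(n)}=n+2$. The equation
\begin{equation}\label{S}
\tfrac14S'^2-\tfrac12SS''+(z+u)S^2=z
\end{equation}
has a unique solution $S=1+\sum_{n\ge1}S_nz^{-n}$ with $S_n\in\bK$. The $S_n$ are the conserved densities, denoted $S_{2n}$ in \cite{BBS} and \cite{N3}. The KdV flows are the derivations $\partial_i$ of $\bK$ that commute with the prime and satisfy $\partial_iu=-2S_i'$. The field $\partial_i\partial_j\log\tau$ is the homogeneous element of $\bK$ of weight $2i+2j-2$ whose $x$-derivative is $\partial_jS_i$.

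\begin{thm}\label{thmBBS}
The subring $\C[S_1,S_2,\dots]$ generates $\bK$ as a module over $\C[\partial_1,\partial_2,\dots]$. A basis of $\bK$ consists of $1$ and the elements \eqref{basis}, where $w$ is replaced by $\tau$ and the indices are arbitrary positive integers satisfying \eqref{tableau}.
\end{thm}

\prf Fix a weight $n\ge1$ and take $g\ge n$. Let $\bA_0$ be the ring $\bA_\lambda$ for $\lambda=0$; it is graded. Define $\pi:\bK\to\bA_0$ by $\pi(u^{(m)})=-2\partial_1^mb_1$.

By \eqref{f} and \eqref{xflow}, the series $z^{-g}b(z)$ satisfies \eqref{S}, so it equals $\pi(S)$. By \eqref{xflow}, $\pi$ is therefore surjective and commutes with $\partial_1,\dots,\partial_g$. The series $\ch\bA_0$ is given by \eqref{chA}, and it agrees with $\ch\bK=\prod_{m\ge2}(1-q^m)^{-1}$ up to $q^{2g+1}$. So $\pi$ is bijective in weights at most $2g+1$.

Since $h_{ij}'=\partial_jb_i$, the map $\pi$ takes $\partial_i\partial_j\log\tau$ to $h_{ij}$ whenever $2i+2j-2\le n$. Indices greater than $g$ do not occur in weight $n$. In this weight the two statements now follow from Theorems \ref{thmred} and \ref{main}. \qed

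The first statement is the conjecture of \cite{BBS}, \S4.1, which is Conjecture 1 of \cite{N3}. The two free resolutions of $\bK$ described in \cite{N3} were conditional on it.

\subsection{A characterization of hyperelliptic Jacobians}\label{secconv}

Let $(X,\Theta)$ be a principally polarized complex abelian variety of dimension $g$, with theta function $\vartheta$. Put $U=X\setminus\Theta$ and $\theta=c_1(\cO_X(\Theta))$. We count elliptic curves among the hyperelliptic Jacobians. The following theorem solves Problem \ref{p2}.

\begin{thm}\label{thmconv}
The following conditions are equivalent.
\begin{enumerate}
\item $(X,\Theta)$ is a product of hyperelliptic Jacobians.
\item The ring of regular functions on $U$ is spanned by $1$ and the derivatives, of all orders $m\ge0$, of the minors of the Hessian of $\log\vartheta$.
\item The restriction map $H^g(X,\C)\to H^g(U,\C)$ is surjective.
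\end{enumerate}
\end{thm}

For the implication (3)$\Rightarrow$(1) we use the following results.

\begin{itemize}
\item[(a)] (Saito; see \cite{MP}.) The Hodge filtration of $\cO_X(*\Theta)$ has terms $\cF_k=\mathcal I_k\otimes\cO_X((k+1)\Theta)$. The $\mathcal I_k$ are nonzero ideal sheaves, trivial outside $\Sing\Theta$. By Koll\'ar's theorem that $(X,\Theta)$ is log canonical, $\mathcal I_0=\cO_X$. The space $\gr_F^{g-1}H^g(U,\C)$ is the $g$-th hypercohomology of the complex
\begin{equation*}
\Omega_X^{g-1}\otimes\cF_0\xrightarrow{\ d\ }\Omega_X^g\otimes\cF_1/\cF_0,
\end{equation*}
placed in degrees $g-1$ and $g$.

\item[(b)] (\cite{MP}, Theorem 28.2.) We have $H^i(X,\cF_k\otimes P)=0$ for all $i>0$, $k\ge0$ and $P\in\operatorname{Pic}^0(X)$.

\item[(c)] (\cite{HJ}, Lemma 3.3 and Proposition 4.1.) Let $(X,\Theta)$ be indecomposable, and let $Z\subset X$ be a nonempty closed subscheme of codimension $r\ge1$. Suppose that $H^i(X,\mathcal I_Z(2\Theta)\otimes P)=0$ for all $i>0$ and $P\in\operatorname{Pic}^0(X)$. Then for $r\le i\le g$ the $i$-th component of the Chern character of $\cO_Z(\Theta)$ is $\theta^i/i!$.

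\item[(d)] If $(X,\Theta)$ is indecomposable, then $\Sing\Theta$ has codimension at least $3$ in $X$ (\cite{EL}). If this codimension equals $3$, then $(X,\Theta)$ is a hyperelliptic Jacobian (\cite{HJ}, Theorem 1.1; independently \cite{MeP}).
\end{itemize}

\prf (1)$\Rightarrow$(2). A hyperelliptic curve has a model $y^2=f(z)$ with $f$ monic of degree $2g+1$. For its Jacobian, the ring of regular functions on $U$ is $\bA_\lambda$ (\cite{Mum}). In suitable linear coordinates $h_{ij}=\partial_i\partial_j\log\sigma$ (\cite{BEL}). After a translation, the Hessians of $\log\sigma$ and $\log\vartheta$ differ by a linear change of coordinates and a constant matrix. These operations preserve the span of all minors, so (2) follows from Theorem \ref{main}. For a product, the ring is the tensor product of the rings of the factors and the Hessian is block diagonal. So (2) holds for products as well.

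(2)$\Rightarrow$(3). The variety $U$ is affine. By the algebraic de Rham theorem and (2), the space $H^g(U,\C)$ is spanned by products of the forms $dt_i$ and $d\zeta_i$, where $\zeta_i=\partial_i\log\vartheta$. Under a lattice translation $\zeta_i$ changes by a constant. Hence $\zeta_i$ is the sum of a smooth function on $U$ and an $\mathbb R$-linear function. So the classes of the $d\zeta_i$, like those of the $dt_i$, come from $H^1(X,\C)$.

(3)$\Rightarrow$(1). Let $(X,\Theta)$ be a product of factors of dimensions $g_j$. Then $U=\prod U_j$ with $U_j$ affine, so $H^g(U,\C)=\bigotimes H^{g_j}(U_j,\C)$. Each factor is nonzero, since it contains the class of the holomorphic volume form. Hence (3) passes to the factors, and we may assume that $(X,\Theta)$ is indecomposable. For $g\le2$ it is then a hyperelliptic Jacobian, so let $g\ge3$.

The class $\theta$ vanishes on $U$. By (3), $H^g(U,\C)$ is therefore a quotient of the Hodge structure $H^g(X,\C)/\theta H^{g-2}(X,\C)$. Consequently,
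\begin{equation*}
\dim\gr_F^{g-1}H^g(U,\C)\le h^{g-1,1}(X)-h^{g-2,0}(X)=g^2-\binom g2=g+\binom g2.
\end{equation*}

By (b), both terms of the complex in (a) have no higher cohomology. The global sections of $\cF_0=\cO_X(\Theta)$ are the constants. So $d$ vanishes on the global sections of the first term, and
\begin{equation*}
\gr_F^{g-1}H^g(U,\C)\cong H^0(X,\cF_1)/\C.
\end{equation*}
Using (b) again, we obtain
\begin{equation}\label{bound}
\chi(\cF_1)\le1+g+\binom g2.
\end{equation}

The right-hand side of \eqref{bound} is less than $2^g=\chi(\cO_X(2\Theta))$. So $\mathcal I_1$ defines a nonempty subscheme $Z$, supported in $\Sing\Theta$. Let $r$ be its codimension. By (b), statement (c) applies to $Z$. The components of the Chern character of $\cO_Z(\Theta)$ with $i<r$ vanish for dimension reasons. Since $\theta^g=g!$, the Riemann--Roch theorem gives
\begin{equation*}
\chi(\cO_Z(2\Theta))=\sum_{i=r}^g\binom gi,\qquad\chi(\cF_1)=\sum_{i=0}^{r-1}\binom gi.
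\end{equation*}
Comparison with \eqref{bound} shows that $r\le3$. Hence $\Sing\Theta$ has codimension at most $3$, and (d) completes the proof. \qed

\begin{rem}
For every other principally polarized abelian variety, further generators are needed. They are known when $\Theta$ is nonsingular (\cite{CN}). We do not determine them in general.
\end{rem}

\section{Examples}

In this section $f_1=0$, so that $f_2=\mu_1/4$. We write $h_{i_1\dots i_n}=\partial_{i_1}\cdots\partial_{i_n}\log w$, and keep the notation $\Delta_{I,J}$ for the minors of $(h_{ij})$.

\subsection{$g=1$}
The basis is $1,h_{11},h_{111},\dots$. The first nontrivial normal form is
\begin{equation*}
h_{11}^2=-\tfrac16h_{1111}-\tfrac13f_2.
\end{equation*}
For $h_{11}=-\wp$ and $f_2=-g_2/4$ this is the equation $\wp''=6\wp^2-g_2/2$.

\subsection{$g=2$}
The basis consists of $1$, all $h_{i_1\dots i_n}$ with $n\ge2$, and all $\partial_1^m\partial_2^n\Delta$ with $m,n\ge0$, where $\Delta=h_{11}h_{22}-h_{12}^2$. Formulas \eqref{flows} and \eqref{h} give, for instance,
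\begin{align*}
h_{11}^2&=-\tfrac16h_{1111}+\tfrac23h_{12}-\tfrac13f_2,\\
h_{11}h_{12}&=-\tfrac16h_{1112}-\tfrac13h_{22},\\
h_{12}^2&=-\tfrac16h_{1122}-\tfrac13\Delta+\tfrac13f_2h_{12}.
\end{align*}

\subsection{$g=4$}
This is the first case not covered by \cite{CN} and \cite{N2}. There are $1$, $10$, $20$, $10$, $1$ standard minors of orders $0,\dots,4$. For every curve, including $y^2=z^9$, the ring $\bA_\lambda$ has the resolution
\begin{equation*}
0\to\cD\to\cD^8\to\cD^{27}\to\cD^{48}\to\cD^{42}\to\bA_\lambda\to0.
\end{equation*}
The two kinds of reduction used in Lemma \ref{lemtab} are illustrated by
\begin{equation*}
\Delta_{14,23}=\Delta_{13,24}-\Delta_{12,34},\qquad\partial_1\Delta_{12,23}=\partial_2\Delta_{12,13}-\partial_3\Delta_{12,12}.
\end{equation*}

\end{document}
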